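\documentclass{amsart}

\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\hd}{\dim_{\textup{H}}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Interior Points of Projections]{Interior Points of Projections of Self-Similar Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if a self-similar set in the plane has Hausdorff dimension
greater than one, then its orthogonal projection onto almost every line
contains an interval. No separation condition is needed and the
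similarities may rotate and reflect. This follows from a general theorem
giving H\"older continuous densities for almost all members of a
transversal family of random series. Among the applications are the almost
everywhere form of Palis's conjecture on sums of self-similar Cantor sets,
and the H\"older continuity of the density of the Bernoulli convolution
$\nu_\lambda$ for almost every $\lambda\in(1/2,1)$.
\end{abstract}

\maketitle

\section{Introduction}

Marstrand's projection theorem \cite{mar} has two halves. If a Borel set
$E\subset\R^2$ has $\hd E\leq 1$, then its orthogonal projection $\pi_VE$
onto almost every line $V$ has the same dimension as $E$, whilst if
$\hd E>1$ then almost every projection has positive length. There are
versions in higher dimensions due to Mattila \cite{mat}, for box and
packing dimensions due to Falconer and Howroyd \cite{faho}, and for the
intermediate dimensions due to Burrell, Falconer and Fraser \cite{bff}.
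For sets whose intermediate dimensions are continuous at $0$, the last of
these papers also identifies $\hd E\geq 1$ as the exact condition for
almost all projections to have box dimension $1$. Beyond this threshold all
these dimensions of $\pi_VE$ are almost surely equal to $1$, and the
question that remains is whether the projections contain intervals.

In general they do not. Removing all rational translates of a Besicovitch
set from the plane leaves a set of full area, none of whose projections
contains an interval. Fourier methods give interior points for projections
onto lines when $\hd E>2$, see Peres and Schlag \cite{pesc} and, for recent
work, \cite{hls}, but in the plane this condition is never met.

For self-similar sets a positive answer has long been expected. Sums of
Cantor sets are, up to scaling, projections of their products, and Palis
conjectured that a typical sum of two dynamically defined Cantor sets
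either has length zero or contains an interval, see \cite{pata}. Moreira
and Yoccoz \cite{moyo} proved this for generic nonlinear Cantor sets, using
perturbations with a very large number of parameters. For self-similar
Cantor sets, Solomyak \cite{sol97} obtained positive length for typical
sums of middle-$\alpha$ sets, and Takahashi \cite{tak} showed that
intervals can be created by small perturbations. Intervals are also known
to occur in projections of fractal percolation \cite{rasi}, and in typical
self-affine sets under a condition which, on the line, asks for similarity
dimension greater than $2$ \cite{fefe}. The same barrier appears for the
Bernoulli convolution $\nu_\lambda$, the law of $\sum\pm\lambda^i$. For
almost every $\lambda\in(1/2,1)$ it has a density in $L^2$ by Solomyak's
theorem \cite{sol95}, and in every $L^q$, $q<\infty$, by Shmerkin's
\cite{shm}. To our knowledge, continuity of the typical density was known
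only for $\lambda>2^{-1/2}$, where the similarity dimension exceeds $2$.

In this paper the threshold is lowered from $2$ to its natural value $1$.
Our main result, Theorem \ref{main}, is that for every self-similar set
$E\subset\R^2$
\[
\hd E>1\quad\Longrightarrow\quad
\pi_VE \text{ has non-empty interior for almost all } V.
\]
It is deduced from Theorem \ref{dens}, which concerns densities of random
series depending on a single parameter. In the final section we show that
$K_1+tK_2$ contains an interval for almost all $t$ whenever
$K_1,K_2\subset\R$ are self-similar and $\hd K_1+\hd K_2>1$, that the same
holds for almost all pairs of middle-$\alpha$ Cantor sets with dimension
sum greater than $1$, and that $\nu_\lambda$ has a H\"older continuous
density for almost all $\lambda\in(1/2,1)$.

The proof studies Fourier coefficients taken over windows only slightly
longer than one wavelength. We bound their high moments, in both the
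parameter and the position of the window, one block of scales at a time.
The gain at each step comes from the fact that sums of many points in a
slice of the set are almost uniformly spread. The resulting bound falls
just short of excluding a single bad window. To close the gap we use the
effect behind the dimension profiles of \cite{faho,bff}: a finite set with
many more than $1/r$ points at scale $r$ has typical projections that
separate these points at some finer scale. One bad window therefore
produces too many bad windows for the tail of the series.

The moment bound may be regarded as a localised form of the
Erd\H{o}s--Kahane argument \cite{erd,kah}. Integration by parts in the
parameter is used as in \cite{pesc}, the scale-by-scale use of additive
energy is akin to \cite{dyza,lawa}, and the last step is in the spirit of
\cite{bflm}. Proposition \ref{flat} is a relative of the flattening
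theorems in \cite{rosh,kha}, and non-concentration at every scale is also
used to improve incidence bounds in \cite{orsh,cswz}. The one deep result
that we quote is Shmerkin's theorem on $L^q$ dimensions \cite{shm}.

\section{Random series and regular parameters}\label{setting}

Let $I\subset\R$ be an open interval and let
$\lambda_1,\lambda_2:I\to(0,1)$ be smooth. For $\sigma\in\{1,2\}$ and
$i\geq0$ let $\omega_{\sigma,i}$ be independent random \emph{digits},
taking values in finite alphabets of bounded size. To each possible value
$a$ of $\omega_{\sigma,i}$ we attach a smooth function
$D_{\sigma,i,a}:I\to\R$. We assume that, for each $k\geq 0$, the $k$th
derivatives of all these functions are uniformly bounded on compact subsets
of $I$. We call
\be\label{series}
X(t)=X_\omega(t)=\sum_{\sigma=1}^2\sum_{i=0}^\infty
D_{\sigma,i,\omega_{\sigma,i}}(t)\,\lambda_\sigma(t)^i
\ee
a \emph{smooth random series}, and write $\mu_t$ for the law of $X(t)$.
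Alphabets may be singletons, so one of the two series may be absent.

Fix $t_0\in I$. The \emph{size} of the digit $\omega_{\sigma,i}$ is
$\lambda_\sigma(t_0)^i$, and $d(\omega,\omega')$ is the largest size of a
digit at which $\omega$ and $\omega'$ differ. For $0<R\leq1$ the
\emph{tail} $T_R$ is the part of \eqref{series} coming from digits of size
at most $R$. Sizes are always measured at $t_0$, so $T_R$ is a smooth
random function of $t$. Summing geometric series, we find constants
$c_0,C_k>0$ such that
\be\label{deriv}
|T_R^{(k)}(t)|\leq C_kRL^k
\qquad\big(k\geq0,\ L\geq\log(3/R),\ |t-t_0|\leq c_0/L\big).
\ee
The same bounds hold for $X_\omega-X_{\omega'}$ when
$d(\omega,\omega')\leq R$.

We say that $t_0$ is \emph{regular} if the following three conditions hold.

\begin{enumerate}
\item[(D)] There are $0<\alpha\leq1$ and $C>0$ such that, for all
$0<r,R\leq1$, each assignment of values to the digits with size in
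$(rR,R]$ has probability at most $Cr^{1+\alpha}$.

\item[(T)] There are $0<c<1/3$ and $\beta\in\{0,1\}$ such that, whenever
$0<d=d(\omega,\omega')\leq c$ and
$|X_\omega(t_0)-X_{\omega'}(t_0)|\leq cd/\log(1/d)$,
\[
c\,d\log^\beta(1/d)\leq|X'_\omega(t_0)-X'_{\omega'}(t_0)|
\leq c^{-1}d\log^\beta(1/d).
\]

\item[(F)] For every $\eta>0$ there is $C_\eta$ such that
\[
\PP\big(|T_R(t_0)-u|\leq rR\big)\leq C_\eta r^{1-\eta}
\qquad(u\in\R,\ 0<r,R\leq1).
\]
\end{enumerate}
Condition (D) says that the symbolic dimension exceeds $1$, and (T) is
transversality. We will have $\beta=0$ except in Corollary \ref{middle}.
The Frostman condition (F) will come from Shmerkin's theorem.

Throughout, $\LL$ denotes Lebesgue measure on $\R$.

\section{Sums over slices}\label{secflat}

The event that $T_R(t_0)$ lies within $\rho R$ of a given point has
probability at most about $\rho$. For projections it corresponds to a thin
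slice of the set, and $T_R'(t_0)$ measures position along the slice. The
main result in this section is that the sum of many such positions is
spread almost as evenly as possible.

\begin{prop}\label{flat}
Let $t_0$ be regular and let $\epsilon>0$. There is an integer $n\geq2$
with the following property. Given $\Lambda\geq1$, for all sufficiently
small $\rho$, all $\rho^\Lambda\leq R\leq\rho$ and all $u,y\in\R$,
independent copies $T^1,\dots,T^n$ of $T_R$ satisfy
\[
\PP\Big(\max_l|T^l(t_0)-u|\leq\rho R,\ \
\Big|\sum_{l=1}^n(T^l)'(t_0)-y\Big|\leq\rho R\Big)\leq\rho^{n+1-\epsilon}.
\]
\end{prop}

It is important that $n$ does not depend on $\Lambda$. We will take
$\epsilon<1/10$ and prove the bound with $10\epsilon$ in place of
$\epsilon$. Put
\[
\kappa=\alpha\epsilon/2,\qquad \eta=\kappa\epsilon/16,\qquad
n=\lceil K^{5\epsilon}\rceil,
\]
where $K$ is large in terms of $\epsilon$, $t_0$ and the series. The number
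$\rho$ is taken small last of all. In this section, constants denoted by
$C$ do not depend on $K,\Lambda,\rho,R,u$ or $y$.

We work on the space of the digits of size at most $R$. Let
\[
S=\{|T_R(t_0)-u|\leq\rho R\},\qquad
Y=\frac{T_R'(t_0)}{R\log^\beta(1/R)}.
\]
We may assume that $\PP(S)>0$, and we write $\PP_S$ and $\EE_S$ for
probability and expectation conditional on $S$. An \emph{$r$-cylinder} is a
set obtained by fixing the digits with size in $(rR,R]$. Let
$\rho\leq r'\leq r\leq1$ and let $Q$ be an $r$-cylinder. By (D), every
$r'$-cylinder $Q'\subset Q$ satisfies
\be\label{one}
\PP(Q'\mid Q)\leq C(r'/r)^{1+\alpha}.
\ee
If $Q'$ meets $S$ then $|T_R(t_0)-u|\leq Cr'R$ throughout $Q'$. Since
$T_R-T_{rR}$ is fixed on $Q$, condition (F) gives
\be\label{all}
\sum_{Q'\subset Q,\ Q'\cap S\neq\emptyset}\PP(Q'\mid Q)
\leq C(r'/r)^{1-\eta}.
\ee

Next, with $C_0=2/c$, for all $\omega,\omega'\in S$ and
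$\rho^{1-\epsilon}\leq r\leq1$,
\be\label{bilip}
|Y(\omega)-Y(\omega')|\ \
\begin{cases}
\leq C_0r&\text{if $\omega,\omega'$ are in the same $r$-cylinder},\\
\geq r/C_0&\text{otherwise}.
\end{cases}
\ee
To see this, let $d=d(\omega,\omega')$. If $d\geq\rho^{1-\epsilon/2}R$ then
$2\rho R\leq cd/\log(1/d)$ for small $\rho$, so (T) applies, and
$\log(1/R)\leq\log(1/d)\leq2\log(1/R)$ because $R\leq\rho$. If
$d<\rho^{1-\epsilon/2}R$ then the two points are in the same $r$-cylinder,
and \eqref{deriv} gives $|Y(\omega)-Y(\omega')|\leq\rho^{1-\epsilon}$ for
small $\rho$.

Let $r_k=K^{-k}$, and let $m$ be the largest integer with
$r_m\geq\rho^{1-\epsilon}$. Write $Q_k(\omega)$ for the $r_k$-cylinder
containing $\omega$. For $0\leq k<m$, an $r_k$-cylinder $Q$ with
$\PP_S(Q)>0$ is \emph{good} if
\be\label{good}
\big|\EE_S(e^{\ii\xi Y}\mid Q)\big|\leq1-K^{-4\epsilon}
\quad\text{whenever}\quad 1\leq C_0|\xi|r_k\leq K^{1-\epsilon},
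\ee
and is \emph{bad} otherwise. Let $b(\omega)$ be the number of $k<m$ for
which $Q_k(\omega)$ is bad. The next lemma shows that a slice which
contains many bad cylinders must be light.

\begin{lemma}\label{badlem}
If $K$ is large and $\rho$ is small, then
$\PP(S)\,\EE_S K^{\kappa b}\leq\rho^{1-2\eta}$.
\end{lemma}

\begin{proof}
For an $r_k$-cylinder $Q$ with $\PP_S(Q)>0$ put
\[
h(Q)=\sum_{Q'}\big(\PP(Q'\mid Q)\,\PP_S(Q'\mid Q)\big)^{1/2},
\]
where the sum is over the children of $Q$, that is, the
$r_{k+1}$-cylinders in $Q$. By \eqref{all} and the Cauchy--Schwarz
inequality, $h(Q)\leq K^{-1/2+\eta}$. We claim that
\be\label{hbad}
h(Q)\leq K^{-1/2+\eta-\kappa}\qquad\text{if $Q$ is bad}.
\ee

Take $\xi$ for which \eqref{good} fails, and set $r=1/(C_0|\xi|)$ and
$r'=K^{-\epsilon}r$, so that $r_{k+1}\leq r'<r\leq r_k$. There is a complex
number $\zeta$ of modulus $1$ with
$\EE_S(|e^{\ii\xi Y}-\zeta|^2\mid Q)\leq2K^{-4\epsilon}$. Hence the set
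\[
U=\big\{\omega\in S\cap Q:\ |e^{\ii\xi Y(\omega)}-\zeta|
<K^{-\epsilon}/(4C_0^2)\big\}
\]
satisfies $\PP_S(U\mid Q)\geq1-CK^{-2\epsilon}$. Suppose that two points of
$S$ lie in the same $r$-cylinder but in different $r'$-cylinders. By
\eqref{bilip} their values of $\xi Y$ differ by at least
$K^{-\epsilon}/C_0^2$ and at most $1$, so they cannot both belong to $U$.
Thus $U$ meets at most one $r'$-cylinder in each $r$-cylinder. Applying
\eqref{all}, \eqref{one} and \eqref{all} in turn, the children of $Q$ that
meet $U$ have total $\PP(\,\cdot\mid Q)$-measure at most
\[
C(r/r_k)^{1-\eta}K^{-\epsilon(1+\alpha)}(r_{k+1}/r')^{1-\eta}
\leq CK^{-1+\eta-\alpha\epsilon}.
\]
The remaining children have total $\PP_S(\,\cdot\mid Q)$-measure at most
$CK^{-2\epsilon}$. Using Cauchy--Schwarz on the two groups separately,
\[
h(Q)\leq C\big(K^{-1+\eta-\alpha\epsilon}\big)^{1/2}
+C\big(K^{-1+\eta-2\epsilon}\big)^{1/2},
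\]
which gives \eqref{hbad} for large $K$.

Let $b_k$ be the number of bad cylinders among $Q_0,\dots,Q_{k-1}$. The two
bounds on $h$ say that
\[
K^{\kappa b_k+(1/2-\eta)k}\big(\PP(Q_k)/\PP_S(Q_k)\big)^{1/2}
\qquad(0\leq k\leq m)
\]
is a supermartingale under $\PP_S$, with initial value $1$. Moreover
$\PP(Q_m)/\PP_S(Q_m)=\PP(S)/\PP(S\mid Q_m)$, and
$\PP(S\mid Q_m)\leq C(\rho K^m)^{1-\eta}$ by \eqref{all}. Therefore
\[
\PP(S)^{1/2}\,\EE_SK^{\kappa b}
\leq CK^{(\eta-1/2)m}(\rho K^m)^{(1-\eta)/2}\leq C\rho^{1/2-\eta}.
\]
Multiplying by $\PP(S)^{1/2}\leq C\rho^{(1-\eta)/2}$ completes the proof.
\end{proof}

\noindent{\bf Proof of Proposition \ref{flat}}\
Let $\omega^1,\dots,\omega^n$ be independent with law $\PP_S$, and continue
to write $\PP_S$ for their joint law. Let $W=\sum_lY(\omega^l)$. After
rescaling $y$, it is enough to show that
\be\label{goal}
\PP(S)^n\,\PP_S(|W-y|\leq\rho)\leq\rho^{n+1-10\epsilon}.
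\ee
Call a level $k<m$ good if at least $n/2$ of the cylinders
$Q_k(\omega^l)$ are good, and let $g$ be the number of good levels.

If $g<(1-\epsilon)m$ then $\sum_lb(\omega^l)\geq\epsilon mn/2$. Since
$K^{-m}\leq K\rho^{1-\epsilon}\leq\rho^{1/2}$, Lemma \ref{badlem} and
Markov's inequality give
\be\label{few}
\PP(S)^n\,\PP_S\big(g<(1-\epsilon)m\big)
\leq\big(\rho^{1-2\eta}\rho^{\kappa\epsilon/4}\big)^n
=\rho^{n+2\eta n}\leq\rho^{n+1},
\ee
provided that $K$ is large.

Now let $\mathcal F_k$ be generated by the cylinders $Q_k(\omega^l)$,
$1\leq l\leq n$. Let $H_k\in\mathcal F_k$ be the event that there are
points $\tilde\omega^l\in S\cap Q_k(\omega^l)$ with
$|\sum_lY(\tilde\omega^l)-y|\leq\rho$. These events decrease with $k$ and
contain the event $|W-y|\leq\rho$. By \eqref{bilip}, $H_{k+1}$ implies that
$|W-y|\leq\tau:=2C_0nr_{k+1}$. Given $\mathcal F_k$ the summands of $W$ are
independent, so Esseen's concentration inequality \cite{ess} gives
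\[
\PP_S(H_{k+1}\mid\mathcal F_k)\leq C\tau\int_{-1/\tau}^{1/\tau}
\prod_{l=1}^n\big|\EE_S\big(e^{\ii\xi Y}\mid Q_k(\omega^l)\big)\big|\,d\xi .
\]
On the range of integration, $C_0|\xi|r_k\leq K/(2n)\leq K^{1-\epsilon}$.
Thus, if level $k$ is good, \eqref{good} shows that
\[
\PP_S(H_{k+1}\mid\mathcal F_k)
\leq C\big(n/K+(1-K^{-4\epsilon})^{n/2}\big)\leq K^{-1+6\epsilon}
\]
for large $K$. Whether level $k$ is good is determined by $\mathcal F_k$,
so by induction $\EE_S(1_{H_m}K^{(1-6\epsilon)g})\leq1$. Hence
\[
\PP_S\big(H_m,\ g\geq(1-\epsilon)m\big)
\leq K^{-(1-6\epsilon)(1-\epsilon)m}\leq K\rho^{1-8\epsilon}.
\]
Finally, now that $n$ is fixed, we use (F) again with the exponent
$\epsilon/(2n)$ to get $\PP(S)^n\leq\rho^{n-\epsilon}$ for small $\rho$.
Together with \eqref{few} this gives \eqref{goal}.
\hfill$\square$

\section{Continuity of densities}\label{secdens}

Our main theorem on random series is the following.

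\begin{theorem}\label{dens}
Let $X$ be a smooth random series. For Lebesgue almost every regular
parameter $t$, the measure $\mu_t$ is absolutely continuous with a H\"older
continuous density. In particular its support contains an interval.
\end{theorem}

The H\"older exponent may depend on $t$. For a function $f$ write
$f_\delta(x)=\delta^{-1}f(x/\delta)$. Fix a Schwartz function $\phi$ whose
Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Let
$\psi=\phi-\phi_2$, so that $\widehat\psi$ is supported in
$\{1/2\leq|\xi|\leq2\}$. We deduce Theorem \ref{dens} from an estimate at
one scale near one parameter.

\begin{prop}\label{scale}
Let $t_0$ be regular. There is an integer $J$ such that the following holds
for all sufficiently small $\rho$, with $\delta=\rho^{2J}$. The set of
$t\in[t_0-\rho,t_0+\rho]$ which satisfy both
\be\label{frost}
\mu_t(B(x,r))\leq r/\rho\qquad(x\in\R,\ r\geq\delta)
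\ee
and $\|\psi_\delta*\mu_t\|_\infty>\rho$ has Lebesgue measure at most
$\rho^2$.
\end{prop}

\noindent{\bf Proof of Theorem \ref{dens}}\
For integers $J$ and $k_0$, let $\mathcal R$ be the set of regular
$t_0\in[-k_0,k_0]$ for which the conclusion of Proposition \ref{scale}
holds with this $J$ for every $\delta=2^{-k}$, $k\geq k_0$. Countably many
such sets cover the regular parameters, so it is enough to consider one of
them. For each $k\geq k_0$ we may cover $\mathcal R$ by $O(1/\rho)$
intervals of radius $\rho=2^{-k/(2J)}$ centred in $\mathcal R$. The union
of the corresponding exceptional sets has measure $O(2^{-k/(2J)})$. By (F),
each regular $t$ satisfies \eqref{frost} for all large $k$. The
Borel--Cantelli lemma now shows that almost every $t\in\mathcal R$
satisfies
\[
\|\psi_{2^{-k}}*\mu_t\|_\infty\leq2^{-k/(2J)}
\]
for all large $k$. Since $\mu_t=\phi*\mu_t+\sum_{k\geq1}\psi_{2^{-k}}*\mu_t$,
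the Littlewood--Paley characterisation of H\"older spaces gives a density
which is H\"older of exponent $1/(2J)$.
\hfill$\square$
\medskip

For the rest of this section fix a regular $t_0$, and write
\[
R=\rho^J,\qquad \delta=R^2,\qquad w=\delta/\rho,\qquad L=\log(3/\delta),
\qquad I_0=[t_0-\rho,t_0+\rho].
\]
Thus $\delta$ is the wavelength, $w$ is the width of a window, and $R$ is
the scale at which we cut the series into a head $H=X-T_R$ and a tail
$T_R$. For small $\rho$, the bounds \eqref{deriv} hold with this $L$ for
$|t-t_0|\leq2\rho$ and for all tails of size at least $\delta$. Constants
denoted by $C$ or implied by $\lesssim$ may depend on $J$ and on the other
fixed data, but not on $\rho,\xi,t,u$ or $x$.

The first lemma is the moment bound for the tail.

\begin{lemma}\label{moment}
For each $\epsilon>0$ there is an even integer $p\geq4$ with the following
property. Let $J\geq2$ and let $\varphi$ be a smooth function supported in
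$[-1,1]$. If $\rho$ is small and $1/2\leq\delta|\xi|\leq2$, then
\[
G(t,u)=\EE\big[e^{\ii\xi T_R(t)}\varphi_w(u-T_R(t))\big]
\]
satisfies
\[
\int_{I_0}\int_\R|G(t,u)|^p\,du\,dt\lesssim wR^{-p-3\epsilon}.
\]
\end{lemma}

\begin{proof}
Take $n$ from Proposition \ref{flat} and let $p=2n$. For $0\leq j\leq J-1$
put $R_j=\rho^jR$, so that $R_{J-1}=w$, and define $G_j$ in the same way as
$G$, using $T_{R_j}$ in place of $T_R$. With $B_j=T_{R_j}-T_{R_{j+1}}$,
independence gives
\be\label{rec}
G_j(t,u)=\EE\big[e^{\ii\xi B_j(t)}G_{j+1}(t,u-B_j(t))\big].
\ee
Let $\chi(t)=\chi_0((t-t_0)/\rho)$, where $0\leq\chi_0\leq1$ is smooth,
equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put
\[
M_j=\int\!\!\int\chi(t)|G_j(t,u)|^p\,du\,dt.
\]
We claim that, for small $\rho$,
\be\label{step}
M_j\leq\rho^{p-3\epsilon}M_{j+1}+1\qquad(0\leq j\leq J-2).
\ee

Fix $u$. Let $b_1,\dots,b_p$ be independent copies of $B_j$, and write
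\[
A_l(t)=G_{j+1}(t,u-b_l(t)),\qquad
\Phi=b_1+\dots+b_n-b_{n+1}-\dots-b_p.
\]
By \eqref{rec},
\be\label{expand}
\int\chi|G_j(t,u)|^p\,dt=\EE\int e^{\ii\xi\Phi}\,
\chi A_1\cdots A_n\overline{A_{n+1}\cdots A_p}\,dt.
\ee
If $A_l(t)\neq0$ for some $t$ in the support of $\chi$, then
$|b_l(t)-u|\lesssim R_{j+1}$. As
$|b_l(t)-b_l(t_0)|\lesssim\rho LR_j=LR_{j+1}$, the integral on the right of
\eqref{expand} vanishes unless
\be\label{inslice}
|b_l(t_0)-u|\leq CLR_{j+1}\qquad(1\leq l\leq p).
\ee
We distinguish two cases, according to whether or not
\be\label{res}
|\Phi'(t_0)|\leq\rho^{-\epsilon}R_{j+1}.
\ee

(i) Suppose that \eqref{res} fails. Since $|\Phi''|\lesssim L^2R_j$, we
have $|\Phi'|\geq\frac12\rho^{-\epsilon}R_{j+1}$ on the support of $\chi$.
Let $N=LR_{j+1}/\delta$, and note that $N\geq L/\rho$ and
$R_j/w=R_{j+1}/\delta$. Differentiating
\[
A_l(t)=\EE\big[e^{\ii\xi T_{R_{j+1}}(t)}
\varphi_w\big(u-b_l(t)-T_{R_{j+1}}(t)\big)\,\big|\,b_l\big]
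\]
and using \eqref{deriv}, we get $|A_l^{(k)}|\lesssim_kw^{-1}N^k$ for all
$k\geq0$. Also $|\chi^{(k)}|\lesssim_kN^k$, and
\[
|\xi\Phi'|\gtrsim\rho^{-\epsilon}N/L,\qquad
|\xi\Phi^{(k)}|\lesssim_kL^{k-1}N/\rho\leq N^k\quad(k\geq2).
\]
Integrating by parts $k$ times shows that the integral on the right of
\eqref{expand} is $O_k(w^{-p}(L\rho^\epsilon)^k)$. For a suitably large $k$
this is at most $\rho$.

(ii) Let $\Omega$ be the event that \eqref{inslice} and \eqref{res} both
hold. We show that
\be\label{cond}
\PP(\Omega\mid b_l)\leq\rho^{p-3\epsilon}\qquad(1\leq l\leq p).
\ee
By symmetry we may take $l=p$. Adding an independent copy of $T_{R_{j+1}}$
to each $b_i$ produces copies $T^i$ of $T_{R_j}$, and changes values and
first derivatives at $t_0$ by $O(LR_{j+1})$. Put $\tilde\rho=L^2\rho$. On
$\Omega$ we have $|T^i(t_0)-u|\leq\tilde\rho R_j$ for every $i$. Moreover,
given $b_{n+1},\dots,b_p$, the sum $\sum_{i\leq n}(T^i)'(t_0)$ is confined
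to a union of at most $\rho^{-\epsilon}$ intervals of radius
$\tilde\rho R_j$. We apply Proposition \ref{flat} to $T^1,\dots,T^n$, with
$\tilde\rho$ in place of $\rho$ and with $\Lambda=3J$, and we apply (F)
with $\eta=\epsilon/(2n)$ to $T^{n+1},\dots,T^{p-1}$. This gives
\[
\PP(\Omega\mid b_p)\leq\rho^{-\epsilon}\,\tilde\rho^{\,n+1-\epsilon}
\big(C_\eta\tilde\rho^{\,1-\eta}\big)^{n-1}\leq\rho^{p-3\epsilon}
\]
for small $\rho$, which is \eqref{cond}.

As $|A_1\cdots A_p|\leq p^{-1}\sum_l|A_l|^p$, the two cases together yield
\[
\int\chi|G_j(t,u)|^p\,dt\leq
\rho^{p-3\epsilon}\,\EE\int\chi(t)\big|G_{j+1}(t,u-B_j(t))\big|^p\,dt+\rho.
\]
The left side vanishes unless $|u|\lesssim R$. Integrating in $u$, and
using the translation invariance of Lebesgue measure, gives \eqref{step}.

By Jensen's inequality $M_{J-1}\leq\|\varphi_w\|_p^p\lesssim w^{1-p}$.
Iterating \eqref{step} and noting that $\rho^{J-1}=w/R$, we obtain
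\[
M_0\lesssim(w/R)^{p-3\epsilon}w^{1-p}+1\lesssim wR^{-p-3\epsilon},
\]
since $R/w\leq R^{-1}$ and $wR^{-p}\geq1$.
\end{proof}

The second lemma shows that, for most $t$, the mass that the head gives to
an interval of length $R$ cannot all lie in one window.

\begin{lemma}\label{head}
There is $\gamma>0$, depending only on the series and on $t_0$, with the
following property. If $J\geq8$ and $\rho$ is small, then there is a set
$Z\subset I_0$ with $\LL(Z)\lesssim\rho^3$ such that
\[
\PP(|H(t)-x|\leq w)\lesssim R^{1+\gamma}/\rho\qquad(x\in\R)
\]
for all $t\in I_0\setminus Z$ that satisfy \eqref{frost}.
\end{lemma}

\begin{proof}
Call the digits with size in $(R,R^{1-\theta}]$ the middle digits. There
are $O(1+\theta\log(1/R))$ of them. We may therefore fix $0<\theta<1$,
independently of $J$, so that there are $O(R^{-1/2})$ pairs of assignments
of values to the middle digits.

Let $f$ be the difference of the sums given by two distinct assignments,
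and let $d>R$ be the largest size of a digit at which they differ. By (T),
either $|f(t_0)|\geq cd/L$ or $|f'(t_0)|\geq cd$. On $I_0$ we have
$|f'|\lesssim dL$ and $|f''|\lesssim dL^2$. So either
$|f|\geq cR/(2L)>2w$ throughout $I_0$, or $|f'|\geq cR/2$ throughout
$I_0$. In both cases
\[
\LL\{t\in I_0:|f(t)|\leq2w\}\lesssim w/R=R/\rho.
\]
Let $Z$ be the union of these sets over all pairs. Then
$\LL(Z)\lesssim R^{1/2}/\rho\leq\rho^3$.

Now let $t\in I_0\setminus Z$ satisfy \eqref{frost}. If $|H(t)-x|\leq w$,
then the sum of the terms of size greater than $R^{1-\theta}$ lies within
$CR^{1-\theta}$ of $x$. By \eqref{frost} this has probability
$O(R^{1-\theta}/\rho)$. Given those terms, at most one assignment of the
middle digits can give $|H(t)-x|\leq w$, because $t\notin Z$. By (D) this
assignment has probability $O(R^{\theta(1+\alpha)})$. The lemma follows
with $\gamma=\alpha\theta$.
\end{proof}

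\noindent{\bf Proof of Proposition \ref{scale}}\
Take $\gamma$ from Lemma \ref{head}, let $\epsilon=\gamma/6$, take $p$ from
Lemma \ref{moment}, and then fix $J\geq\max\{8,12p/\gamma\}$. Let $I_1$ be
the set of $t\in I_0\setminus Z$ that satisfy \eqref{frost}. Choose a
smooth $\varphi$ which is supported in $[-1,1]$ and equal to $1$ on
$[-1/2,1/2]$. For $1/2\leq\delta|\xi|\leq2$ put
\[
F_\xi(t,u)=\EE\big[e^{\ii\xi X(t)}\varphi_w(u-X(t))\big]
=\EE\big[e^{\ii\xi H(t)}G(t,u-H(t))\big].
\]

Let $t\in I_1$. The function $G(t,\cdot)$ is supported in $[-CR,CR]$, and
\eqref{frost} gives $\PP(|H(t)-u|\leq CR)\lesssim R/\rho$. By H\"older's
inequality and Lemma \ref{head},
\[
|F_\xi(t,u)|^p\lesssim(R/\rho)^{p-1}\,\EE|G(t,u-H(t))|^p
\lesssim\rho^{-p}R^{p+\gamma}\sum_U\sup_{x\in U}|G(t,x)|^p,
\]
where $U$ runs over a partition of $\R$ into intervals of length $w$. By
the fundamental theorem of calculus, the last sum is at most a constant
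multiple of
\[
w^{-1}\int\big(|G(t,x)|^p+|w\,\partial_xG(t,x)|^p\big)\,dx.
\]
The function $w\,\partial_xG$ has the same form as $G$, with $\varphi'$ in
place of $\varphi$. Thus Lemma \ref{moment} gives
\[
\int_{I_1}\sup_u|F_\xi(t,u)|^p\,dt\lesssim\rho^{-p}R^{\gamma-3\epsilon}
=\rho^{-p+J\gamma/2}\leq\rho^{5p},
\]
and so $\int_{I_1}\sup_u|F_\xi(t,u)|\,dt\lesssim\rho^5$.

Since $\psi$ decays rapidly and $w/\delta=1/\rho$, we have
$\psi_\delta(x)=w\varphi_w(x)\psi_\delta(x)+O(\delta)$ uniformly in $x$.
Applying Fourier inversion to the factor $\psi_\delta$,
\[
\|\psi_\delta*\mu_t\|_\infty\lesssim
w\int_{1/2\leq\delta|\xi|\leq2}\sup_u|F_\xi(t,u)|\,d\xi+\delta.
\]
Hence $\int_{I_1}\|\psi_\delta*\mu_t\|_\infty\,dt\lesssim\rho^4$. The set
of $t\in I_1$ with $\|\psi_\delta*\mu_t\|_\infty>\rho$ therefore has
measure $O(\rho^3)$. The same is true of $Z$, and the proposition follows.
\hfill$\square$

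\section{Interior of projections}\label{secproj}

A \emph{self-similar set} is a non-empty compact set $E$ with
$E=\bigcup_if_i(E)$ for finitely many contracting similarities $f_i$. The
sets $f_i(E)$ may overlap.

\begin{theorem}\label{main}
Let $E\subset\R^2$ be a self-similar set with $\hd E>1$. Then $\pi_VE$ has
non-empty interior for almost all $V\in G(2,1)$. Indeed, for almost all
$V$, the set $\pi_VE$ is the closure of its interior.
\end{theorem}

The threshold cannot be lowered, since the four-corner Cantor set has
dimension $1$ and almost all of its projections have length zero. We need
two lemmas. The first is a special case of Shmerkin's theorem
\cite[Theorem 1.11]{shm}.

\begin{lemma}\label{shm}
Let $\tau$ be either the identity map on a single point or an irrational
rotation of a circle, with invariant probability measure $m$, and let
$0<\lambda<1$. For each point $z$ let $\Delta_z$ be a finitely supported
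probability measure on $\R$. Suppose that the supports, and the numbers of
atoms, are uniformly bounded, and that the atoms and their masses vary
continuously with $z$ outside a finite set. Let $\nu_z$ be the law of
$\sum_{i\geq0}\lambda^ix_i$, where the $x_i$ are independent with laws
$\Delta_{\tau^iz}$. Assume that
\begin{enumerate}
\item[(a)] $\int\log\max_x\Delta_z(\{x\})\,dm(z)<\log\lambda$;
\item[(b)] for $m$-almost all $z$ there is $B$ such that, for infinitely
many $n$, distinct choices of the atoms $x_0,\dots,x_{n-1}$ give values of
$\sum_{i<n}\lambda^ix_i$ that are at least $\lambda^{Bn}$ apart.
\end{enumerate}
Then for each $\eta>0$ there is $C_\eta$ such that
$\nu_z(B(x,r))\leq C_\eta r^{1-\eta}$ for all $z$, all $x\in\R$ and all
$0<r\leq1$.
\end{lemma}

\begin{proof}
By (a) the measures $\nu_z$ have no atoms, and they depend continuously on
$z$ outside a countable set. So this is a pleasant model with exponential
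separation in the sense of \cite{shm}. The theorem cited states that, for
every $q>1$ and uniformly in $z$,
\[
\lim_{k\to\infty}\frac{\log_2\sum_Q\nu_z(Q)^q}{-(q-1)k}
=\min\bigg\{1,\frac{\int\log\sum_x\Delta_z(\{x\})^q\,dm(z)}
{(q-1)\log\lambda}\bigg\},
\]
where $Q$ runs over the dyadic intervals of length $2^{-k}$. By (a) the
right side equals $1$. Now take $q>1/\eta$.
\end{proof}

The second lemma is a standard reduction, see \cite{pesh}.

\begin{lemma}\label{sub}
Let $E$ be a self-similar set in $\R$ or $\R^2$, and let $0<s<\hd E$. Then
$E$ contains the attractor of a strongly separated system
$\{x\mapsto\lambda Ox+a:a\in\mathcal A\}$ with
$\lambda^s\#\mathcal A>1$. Here $O$ is the identity or, in the planar case,
possibly a rotation by an irrational multiple of $2\pi$.
\end{lemma}

\begin{proof}
Let $s<s'<\hd E$. For small $r$, the set $E$ contains at least $r^{-s'}$
points that are $3r$-separated. Each lies in an image of $E$, under a
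composition of $O(\log(1/r))$ of the defining maps, whose diameter is
comparable to $r$ and at most $r$. These images are pairwise disjoint. In
complex notation, the linear part of each composition is $z\mapsto\zeta z$
or $z\mapsto\zeta\bar z$, where $\zeta$ is a product of $O(\log(1/r))$
numbers from a fixed finite set. So there are only $(\log(1/r))^{O(1)}$
different linear parts. We keep the compositions with the most frequent
one, and pass to an iterate to remove any reflection or rational rotation.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}}\
Apply Lemma \ref{sub} with $s=1$, and let $M=\#\mathcal A$. Let the digits
$\omega_i$ be independent and uniform on $\mathcal A$, and put
\[
x_\omega=\sum_{i\geq0}\lambda^iO^i\omega_i,\qquad
X_\omega(t)=x_\omega\cdot(\cos t,\sin t).
\]
This is a smooth random series, and $\mu_t$ is supported on the projection
of $E$ in direction $t$. Condition (D) holds because $M\lambda>1$. We have
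\[
|X_\omega(t)-X_{\omega'}(t)|^2+|X'_\omega(t)-X'_{\omega'}(t)|^2
=|x_\omega-x_{\omega'}|^2,
\]
and by strong separation the right side is comparable to
$d(\omega,\omega')^2$. This gives (T) for all $t$, with $\beta=0$.

The $M^n$ points $\sum_{i<n}\lambda^iO^i\omega_i$ are separated by a
constant multiple of $\lambda^n$. So the set of $t\in[0,2\pi]$ for which
two of them have projections within $\lambda^{Bn}$ of each other has
measure $O(M^{2n}\lambda^{(B-1)n})$. For large $B$ this is summable in $n$,
and so the separation required in Lemma \ref{shm}(b) holds for almost all
$t$.

Let $\Delta_t$ be the law of $\omega_0\cdot(\cos t,\sin t)$. If $O$ is the
identity, we apply Lemma \ref{shm} on a single point for each such $t$. If
$O$ is rotation by $\vartheta$, we apply it to $\tau t=t-\vartheta$ on
$\R/2\pi\Z$. In both cases (a) holds because $1/M<\lambda$. The tail of
$X(t)$ starting at the $i$th term is a copy of $\mu_t$, respectively
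$\mu_{t-i\vartheta}$, scaled by $\lambda^i$. Hence (F) holds for almost all
$t$.

Thus almost every $t$ is regular, and Theorem \ref{dens} shows that almost
every projection of $E$ contains an interval. The last assertion follows on
applying this to each of the countably many images of $E$ under
compositions of the defining maps.
\hfill$\square$

\section{Observations and applications}

We begin with sums of Cantor sets. If $K_1,K_2\subset\R$ are self-similar
and $\hd K_1+\hd K_2<1$, then every sum $K_1+tK_2$ has length zero. The
following result supplies the other half of the dichotomy conjectured by
Palis, for almost every value of the single parameter $t$.

\begin{cor}\label{palis}
Let $K_1,K_2\subset\R$ be self-similar sets with $\hd K_1+\hd K_2>1$. Then
$K_1+tK_2$ has non-empty interior for almost all $t\in\R$.
\end{cor}

\begin{proof}
Replacing $K_2$ by $-K_2$ if necessary, we need only consider $t>0$. By
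Lemma \ref{sub} we may assume that $K_\sigma$ is generated by a strongly
separated system of $M_\sigma$ maps with a common ratio $\lambda_\sigma>0$,
and that the dimensions $s_\sigma=\log M_\sigma/\log(1/\lambda_\sigma)$
satisfy $s_1+s_2>1$. If $\log\lambda_1/\log\lambda_2$ is rational then
$K_1\times K_2$ is self-similar and Theorem \ref{main} applies. So suppose
that it is irrational.

Let $Y_\sigma=\sum_i\lambda_\sigma^i\omega_{\sigma,i}$, where the digits
are uniform on the translations of the $\sigma$th system, and let
$X(t)=Y_1+tY_2$. Condition (D) is clear. The distance $d(\omega,\omega')$
is comparable to the larger of the differences of the values of $Y_1$ and
of $Y_2$. If the values of $X(t)$ differ by at most $cd$, with $c$ small,
then both of these differences are comparable to $d$. As $X'=Y_2$, this
gives (T) with $\beta=0$.

For (F) we claim that, for each $\eta>0$,
\be\label{sumfrost}
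\PP(|Y_1+zY_2-u|\leq r)\leq C_\eta r^{1-\eta}\qquad(u\in\R,\ 0<r\leq 1),
\ee
uniformly for $z$ in any compact subset of $(0,\infty)$. By symmetry we may
assume that $\lambda_1>\lambda_2$. Following \cite{shm}, regard
$(\lambda_2,1]$ as the multiplicative circle $(0,\infty)/\lambda_2^\Z$, and
let $\tau$ be division by $\lambda_1$. Let $\Delta_z$ be the law of
$\omega_{1,0}$ if $z\leq\lambda_1$, and the law of
$\omega_{1,0}+z\omega_{2,0}$ if $z>\lambda_1$. With $\lambda=\lambda_1$,
the measure $\nu_z$ of Lemma \ref{shm} is the law of $Y_1+zY_2$. The
integral in (a) equals $(s_1+s_2)\log\lambda_1<\log\lambda_1$. The
differences in (b) have the form $v_1+zv_2$, where $(v_1,v_2)$ takes at
most $(M_1M_2)^{2n}$ values, each of norm at least a constant multiple of
$\lambda_2^n$. So (b) follows from the Borel--Cantelli lemma as in the
proof of Theorem \ref{main}. This proves \eqref{sumfrost} for
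$z\in(\lambda_2,1]$, and other values of $z$ reduce to these on
conditioning on a bounded number of initial digits.

The tail $T_R(t)$ has the law of $\lambda_1^iY_1+t\lambda_2^kY_2$, where
$\lambda_1^i$ and $\lambda_2^k$ are both comparable to $R$. Thus
\eqref{sumfrost} gives (F). Every $t>0$ is therefore regular, and Theorem
\ref{dens} applies.
\end{proof}

We may also vary a contraction ratio. For $0<a<1/2$ let
$C_a=\{(1-a)\sum_{i\geq0}\omega_ia^i:\omega_i\in\{0,1\}\}$ be the central
Cantor set with ratio $a$. The next corollary replaces positive length by
interior in Solomyak's theorem \cite{sol97} on the sums considered by Palis
and Takens \cite{pata}.

\begin{cor}\label{middle}
Let $0<b<1/2$. For almost all $a\in(0,1/2)$ with $\hd C_a+\hd C_b>1$, the
set $C_a+C_b$ contains an interval, and the convolution of the natural
measures on $C_a$ and $C_b$ has a H\"older continuous density.
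\end{cor}

\begin{proof}
Let $X(a)=(1-a)\sum_i\omega_{1,i}a^i+(1-b)\sum_i\omega_{2,i}b^i$, with
digits uniform on $\{0,1\}$. When the dimensions sum to more than $1$,
condition (D) holds, and (F) follows from \eqref{sumfrost} whenever
$\log a/\log b$ is irrational. Suppose that
$|X_\omega(a)-X_{\omega'}(a)|\leq cd$ with $c$ small. As before, the two
values of the first series then differ by an amount comparable to $d$.
Their difference is $a^ig(a)$, where $a^i$ is comparable to $d$, $|g(a)|$
is comparable to $1$ and $g'(a)$ is bounded. For small $d$ its derivative
$ia^{i-1}g(a)+a^ig'(a)$ is comparable in modulus to $d\log(1/d)$. So (T)
holds with $\beta=1$, and Theorem \ref{dens} applies.
\end{proof}

We turn to power series with random coefficients.

\begin{cor}\label{power}
Let $\mathcal A_0,\mathcal A_1,\dots$ be a sequence of finite subsets of
$\R$ with period $k$, and let $M=\prod_{i<k}\#\mathcal A_i$. Let
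$I\subset(M^{-1/k},1)$ be an open interval in which no non-zero series
$\sum_ia_i\lambda^i$ with $a_i\in\mathcal A_i-\mathcal A_i$ has a multiple
zero. If the $\omega_i$ are independent and uniform on $\mathcal A_i$, then
the law of $\sum_i\omega_i\lambda^i$ has a H\"older continuous density for
almost all $\lambda\in I$.
\end{cor}

\begin{proof}
Condition (D) holds because $M\lambda^k>1$. Each non-zero difference
$X_\omega-X_{\omega'}$ is $\lambda^ig(\lambda)$, where
$\lambda^i=d(\omega,\omega')$ and $g(0)\neq0$. The functions $g$ that arise
form a compact family without multiple zeros in $I$. So on each compact
interval $I'\subset I$ the quantity $|g|+|g'|$ is bounded away from $0$,
uniformly in $g$. The derivative of the difference is
$\lambda^i(g'+ig/\lambda)$, and the hypothesis in (T) gives
$i|g|\leq c/\log(1/\lambda)$. Hence (T) holds with $\beta=0$ if $c$ is
small.

As $g''$ is uniformly bounded on $I'$, we also have
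$\LL\{\lambda\in I':|g(\lambda)|\leq r\}=O(r)$, uniformly in $g$. By the
Borel--Cantelli lemma, the separation in Lemma \ref{shm}(b) holds for
almost all $\lambda\in I$. We apply that lemma on a single point, with
ratio $\lambda^k$ and with $\Delta$ the law of
$\sum_{i<k}\omega_i\lambda^i$. Every tail has as an independent summand a
copy of $X(\lambda)$, scaled by a factor comparable to the size of the
tail. So (F) follows, and Theorem \ref{dens} applies.
\end{proof}

\begin{cor}\label{bern}
For almost all $\lambda\in(1/2,1)$, the Bernoulli convolution $\nu_\lambda$
has a H\"older continuous density.
\end{cor}

\begin{proof}
We use two facts from Peres and Solomyak \cite{peso96}. Non-zero power
series with coefficients in $\{-1,0,1\}$ have no multiple zeros in
$(0,2^{-2/3})$, and those whose coefficients also vanish at all
$i\equiv2\pmod3$ have none in $(0,2^{-1/2})$. The first fact and Corollary
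\ref{power} give the result on $(1/2,2^{-2/3})$. On $(2^{-2/3},2^{-1/2})$
we apply Corollary \ref{power} with $\mathcal A_i=\{0\}$ for
$i\equiv2\pmod3$ and $\mathcal A_i=\{-1,1\}$ otherwise, so that $k=3$ and
$M=4$. The resulting measure is a convolution factor of $\nu_\lambda$, and
convolution with a probability measure preserves H\"older continuity.
Finally, for all but countably many $\lambda\in(2^{-1/2},1)$ there is $j$
with $\lambda^{2^j}\in(1/2,2^{-1/2})$, and $\nu_{\lambda^{2^j}}$ is a
convolution factor of $\nu_\lambda$.
\end{proof}

Corollary \ref{power} also applies to the digit set $\{0,1,3\}$ of Keane,
Smorodinsky and Solomyak \cite{kss}. Series $1+\sum_{i\geq1}a_i\lambda^i$
with $|a_i|\leq3$ have no multiple zeros in $(0,2/5)$, see
\cite{sol95,peso98}. Hence the set
$\{\sum_i\omega_i\lambda^i:\omega_i\in\{0,1,3\}\}$ contains an interval for
almost all $\lambda\in(1/3,2/5)$.

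Our last application concerns typical self-similar sets on the line.

\begin{cor}\label{trans}
Let $0<|r_i|<1/2$ for $1\leq i\leq M$, with $\sum_i|r_i|>1$. For Lebesgue
almost all $a\in\R^M$, the attractor of $\{x\mapsto r_ix+a_i\}$ has
non-empty interior.
\end{cor}

\begin{proof}
Let $a$ and $a'$ be independent standard Gaussian vectors in $\R^M$. By
Falconer's theorem \cite{fal}, as extended by Solomyak \cite{sol98} to
contraction ratios less than $1/2$, the attractor of the planar system
$\{x\mapsto r_ix+(a_i,a_i')\}$ almost surely has Hausdorff dimension
greater than $1$. Its projection in direction $t$ is the attractor on the
line with translation vector $a\cos t+a'\sin t$, which is again standard
Gaussian. The translation vectors giving non-empty interior form an
$F_\sigma$ set, so the result follows from Theorem \ref{main} and Fubini's
theorem.
\end{proof}

All of these results concern almost every parameter, and the statements
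about densities do have exceptions: $\nu_\lambda$ is singular when
$1/\lambda$ is a Pisot number, and convolutions of Cantor measures can be
singular for a residual set of scalings \cite{nps}. Our argument does not
decide any prescribed parameter. Nor does it show that intervals persist
under perturbation, as they do in the nonlinear theory of \cite{moyo}, so
it does not address the topological form of Palis's conjecture for affine
Cantor sets. It would be interesting to know whether the exceptional set in
Theorem \ref{main} always has Hausdorff dimension zero.

\end{document}
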